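\documentclass[oneside,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\X}{\mathbb X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{A derivation of the large $N$ limit for the real time dynamics of the $O(N)$ quantum field theory in $1+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the time dependent large $N$ approximation is asymptotically exact for the $O(N)$ symmetric $\phi^4$ quantum field theory in two space-time dimensions. There is no ultraviolet cutoff, the coupling and the time are arbitrary, and the initial state may be non-Gaussian and far from equilibrium. Any fixed number of field components evolve like independent free fields with a self-consistent mass, up to an error of order $N^{-1/2}$ in trace norm. For local observables the result holds in infinite volume. The proof carries Pickl's counting method over from particles to field components. Bad components are weighted by their energy, and Nelson's stability estimate is applied to them alone.
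\end{abstract}

\section{Introduction}

When a quantum field has a large number $N$ of components, one expects each of them to move like a free field whose mass is fixed by the average over all the others. This is the large $N$ approximation \cite{CJP}. Its time dependent version \cite{CM,CHKM} is one of the few non-perturbative descriptions of quantum fields out of equilibrium, and a standard tool for cosmological preheating \cite{BVHS} and quantum quenches \cite{SC,SB,PMFC}. Its derivation rests on a formal saddle point argument.

The rigorous theory concerns equilibrium states and classical fields. Kupiainen established the $1/N$ expansion for lattice models and for the two dimensional Euclidean field theory \cite{K1,K2}. Shen, Smith, Zhu and Zhu obtained large $N$ limits of Euclidean measures and of their stochastic quantization \cite{SSZZ,SZZ}. Liu, Liu and Oh treated a system of stochastic classical wave equations \cite{LLO}. The real time results of Hepp and Donald \cite{Hepp,Donald} concern the classical limit, in which quantum fluctuations disappear. In the large $N$ limit they survive and generate the mass. To our knowledge this limit has not been proved for the unitary dynamics of an interacting relativistic field. The equilibrium results do not cover it, since the states of interest lie an energy of order $N$ above the ground state.

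We settle the problem in $1+1$ dimensions. Space $\X$ is either a circle or the real line. On the circle we put $\chi=1$ and read momentum integrals as sums. On the line we fix $\chi\in C_c^\infty$ with $0\le\chi\le1$; this function will be removed in Corollary \ref{cor}. Let $\mathcal F$ be the bosonic Fock space over $L^2(\X)$, with vacuum $\Omega$ and number operator $\cN$. Fix $m>0$, put $\omega=(m^2-\partial_x^2)^{1/2}$ and $H_0=d\Gamma(\omega)$, and for real $f$ let
$$\phi(f)=2^{-1/2}\big(a^*(\omega^{-1/2}f)+a(\omega^{-1/2}f)\big),\qquad \pi(f)=i[H_0,\phi(f)].$$
One component lives in $\cH=\mathcal F\otimes\mathcal K$. The fields do not act on the separable Hilbert space $\mathcal K$, which only serves to purify mixed states. On $\cH^{\otimes N}$ an index $j$ means that an operator acts on the $j$-th factor. With $\Phi^2=\sum_j\phi_j^2$ the Hamiltonian is
\begin{equation}\label{HN}
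H_N=\sum_{j=1}^NH_{0,j}+\int\chi^2\Big(\frac\mu2\,\wick{\Phi^2}+\frac{\lambda}{4N}\,\wick{(\Phi^2)^2}\Big)dx ,
\end{equation}
where the colons denote Wick ordering. Here $\lambda>0$ and $\mu\in\mathbb R$ are arbitrary, so double well potentials are included. We study $\Psi_N^t=e^{-itH_N}\Psi_N^0$ for $\Psi_N^0$ symmetric under permutations of the components.

Write $B(x)=\chi(x)\wick{\phi(x)^2}$ and $B(f)=\int f(x)B(x)dx$. The large $N$ approximation asserts that each component is in the state $\psi^t\in\cH$ which solves
\begin{equation}\label{mf}
i\dot\psi^t=h^t\psi^t,\qquad h^t=H_0+\tfrac12B(\mu\chi+\lambda\rho^t),\qquad\rho^t(x)=\la\psi^t,B(x)\psi^t\ra .
\end{equation}
Where $\chi=1$, this is a Klein--Gordon field with squared mass $m^2+\mu+\lambda\rho^t(x)$.

Our starting point is the method of Pickl \cite{P1}. He derives the Hartree equation by counting the ``bad'' particles, those outside the mean field state, and proving a Gr\"onwall inequality for their relative number. We let the components of the field play the part of the particles. Each ``particle'' then has infinitely many degrees of freedom. The pair interaction is unbounded from above and, because of the Wick ordering, from below.

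One difference should be kept in mind. It is not enough that few components are bad. Shifting a single component by $\sqrt Nf(x)$ changes the relative number of bad components by at most $1/N$, but it changes $\Phi^2/N$ by $f^2$. The count must therefore register how bad a component is.

\section{The strategy}

In what follows $\psi\in\cH$ and $\Psi\in\cH^{\otimes N}$ are normalized, $\Psi$ is symmetric, and $\la X\ra=\la\Psi,X\Psi\ra$, unless stated otherwise. The projectors in the first definition are those of \cite{P1}.

\begin{definition}
Let $p=|\psi\ra\la\psi|$ and $q=1-p$. For $S\subset\{1,\dots,N\}$ let $P_S=\prod_{j\in S}q_j\prod_{j\notin S}p_j$. The weighted number of bad components is
$$\alpha_N(\Psi,\psi)=\la q_1(1+H_{0,1})q_1\ra .$$
\end{definition}

The $P_S$ are mutually orthogonal and sum to one. For every operator $X$ on $\cH$,
\begin{equation}\label{count}
\sum_S\sum_{j\in S}\la P_S\Psi,X_jP_S\Psi\ra=N\la q_1X_1q_1\ra .
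\end{equation}
A second functional measures the fluctuation of the mean field.

\begin{definition}\label{defU}
For real $\rho\in L^2(\X)$ let $F(x)=B(x)-\rho(x)$ and
$$Z_S=\sum_{j\in S}F_j,\qquad U_S=\int\wick{Z_S^2}\,dx=\sum_{\substack{i,j\in S\\ i\ne j}}\int F_iF_j\,dx+\sum_{j\in S}R_j ,$$
where $R=\int\chi^2\wick{\phi^4}dx-2B(\rho)+\|\rho\|_{L^2}^2$. For $S=\{1,\dots,N\}$ we write $U=U_S$ and $\Xi=Z_S/N$. With the choice $\rho(x)=\la\psi,B(x)\psi\ra$ we set
$$\beta_N(\Psi,\psi)=\frac{\lambda}{4N^2}\la U\ra .$$
\end{definition}

\subsection{Control of $\alpha$}

Let $h=H_0+\frac12B(\mu\chi+\lambda\rho)$ and $e=\la\psi,h\psi\ra$. The mean field energy is
$$\cE(\psi)=\la\psi,H_0\psi\ra+\frac\mu2\int\chi\rho+\frac\lambda4\int\rho^2=e-\frac\lambda4\int\rho^2 .$$
Expanding the square in $U$ gives
\begin{equation}\label{split}
H_N=\sum_jh_j+\frac\lambda{4N}U-\frac{\lambda N}4\int\rho^2,\qquad
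\frac{\la H_N\ra}N-\cE(\psi)=\la h_1-e\ra+\beta_N .
\end{equation}
The left side of the second identity is conserved. On the right side we shall remove the terms containing $p_1$, which have finite rank. What remains is the energy of the bad components plus $\beta_N$, and only finite rank operators have to be commuted with the interaction.

Energy conservation was combined with counting in \cite{KP,P2}. A Gr\"onwall estimate for the number plus the energy of the excitations, with the linear terms removed, is used for the Gross--Pitaevskii equation in \cite{BS,BK}. We borrow this idea.

\subsection{Convergence of the reduced density matrices}

Let $\gamma_n^\Psi$ be the reduced density matrix of the first $n$ components. Since $1-p_1\cdots p_n\le q_1+\dots+q_n$, the usual bound of the trace distance by the fidelity gives
\begin{equation}\label{trace}
\operatorname{tr}\big|\gamma_n^\Psi-p^{\otimes n}\big|\le2\sqrt n\,\|q_1\Psi\|\le2\sqrt{n\alpha_N}.
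\end{equation}

\subsection{The role of the weight}

Two sign problems arise. First, $h$ need not be bounded from below, since the squared mass $m^2+\mu+\lambda\rho$ may be negative. We shall therefore give each bad component the additional weight $L(1+w)$, where $L$ is large and $w$ is the squared amplitude of finitely many field modes. As $w$ is a function of $\phi$, it commutes with the interaction.

Second, $U$ is not positive. Nelson's estimate bounds it from below at the price of a small multiple of $\sum_j\cN_j$. This price is of order $N$ even if all components are good. We avoid it by applying the estimate, in each sector $P_S$, only to the components in $S$.

\subsection{Tools from field theory}

Put $\|a\|_{(r)}=\|(\cN+1)^ra\|$. For a scalar or Hilbert space valued distribution $G$ on $\X$ let
$$\|G\|_\pm^2=\int\la k\ra^{\pm1/2}\|\widehat G(k)\|^2dk,\qquad\la k\ra=(1+k^2)^{1/2},$$
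with the unitary Fourier transform. These are the norms of $H^{\pm1/4}$, so $|\int\la G,G'\ra dx|\le\|G\|_+\|G'\|_-$. We write $\la a|_1:\cH^{\otimes N}\to\cH^{\otimes(N-1)}$ for the scalar product with $a$ in the first factor.

We use the standard number estimate \cite[Section X.7]{RS}: a Wick monomial $W$ of degree $d$ with square integrable kernel $\kappa$ satisfies
\begin{equation}\label{number}
\|Wa\|_{(r)}\le C_r\|\kappa\|_{L^2}\|a\|_{(r+d/2)}\qquad(r\in\mathbb R).
\end{equation}
An index $K$ will mean that $\phi$ is replaced by its part with momenta $|k|\le K$. H\"older's inequality with exponents $4$ and $4/3$ gives
$$\int_{\max(|l|,|k-l|)\ge K}\frac{dl}{\omega(l)\omega(k-l)}\le C(1+K+|k|)^{-3/4}\qquad(K\ge0).$$
Hence, for $K\ge1$, the kernels of $B(f)$ and of $B(f)-B_K(f)$ have norms at most
\begin{equation}\label{kernel}
C\|\chi f\|_{H^{-1/3}}\qquad\text{and}\qquad CK^{-1/24}\|\chi f\|_{H^{-1/3}} .
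\end{equation}
Young's inequality for four functions in $L^{4/3}$ shows that the kernels of $\int\chi^2\wick{\phi^4}$ and $\int B_1B_2$ are square integrable, and that the cutoff changes them by at most $CK^{-1/8}$. From (\ref{number}) and (\ref{kernel}) we obtain
\begin{align}
\|B(f)a\|_{(r)}&\le C_r\|f\|_-\|a\|_{(r+1)},\label{B0}\\
\|B(\cdot)a\|_-&\le C\|a\|_{(1)},\label{B1}\\
\big\|\la B(\cdot)a|_1\Psi\big\|_+&\le C\|a\|_{(1)}\|\Psi\| .\label{B2}
\end{align}
For (\ref{B1}) use $\|\chi e^{-ikx}\|_{H^{-1/3}}\le C\la k\ra^{-1/3}$ and the integrability of $\la k\ra^{-7/6}$. Inequality (\ref{B2}) holds for every $\Psi$; it follows from (\ref{B0}) by duality, after expanding $\Psi$ in a basis of the other $N-1$ factors. In particular $\rho=\la\psi,B(\cdot)\psi\ra$ obeys $\|\rho\|_+\le C\|\psi\|_{(1)}$. For this $\rho$ the three bounds hold for $F$ as well, with constants depending on $\|\psi\|_{(1)}$.

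If $\Psi$, $a$ and $\Theta\in\cH^{\otimes(N-1)}$ lie in the domains of the squared total number operators, then for $j\ge2$
\begin{equation}\label{pair}
\Big\la\Psi,\Big(\int F_1F_j\,dx\Big)a\otimes\Theta\Big\ra=\int\big\la\,\la F(x)a|_1\Psi,\;F_j(x)\Theta\big\ra\,dx .
\end{equation}
This is evident with a cutoff $K$, and both sides converge by the bounds above.

The next lemma is Nelson's argument \cite{N1}, with the dependence on the number of components recorded. We realize $\mathcal F$ as $L^2$ of the Gaussian probability measure of the field, so that $U_S$ and $Z_S(f)$ become multiplication operators.

\begin{lemma}\label{nelson}
Let $\|\rho\|_{L^2}\le M$, $|S|=n\ge1$ and $\cN_S=\sum_{j\in S}\cN_j$. Then $e^{-sU_S}$ is integrable for all $s>0$. There is a $C$, independent of $n$ and $\varepsilon\in(0,1]$, such that for all $\Psi\in D(\cN_S^2)$
\begin{equation}\label{nel}
\la U_S\ra\ge\tfrac12\|Z_S\Psi\|_-^2-\varepsilon n\la\cN_S\ra-Cn\log^2(2n/\varepsilon)\,\|\Psi\|^2 .
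\end{equation}
If $\rho=0$, then also $U_S\ge-\varepsilon n\cN_S-Cn\log^2(2/\varepsilon)$.
\end{lemma}

\begin{proof}
We use two known facts. A polynomial $P$ of degree at most four in a Gaussian field satisfies $\|P\|_{L^r}\le(r-1)^2\|P\|_{L^2}$ for $r\ge2$ \cite{N2}. Therefore
\begin{equation}\label{tail}
\mathbb P(|P|>1)\le C\exp\big(-c\|P\|_{L^2}^{-1/2}\big).
\end{equation}
Gross' inequality \cite{Gross} states that $\mathbb E|f|^2\log|f|^2\le2\la f,\cN_Sf\ra$ for $\|f\|=1$. With Jensen's inequality it gives, for real polynomials $Y$ of degree at most four,
\begin{equation}\label{lsi}
\cN_S+Y\ge-\tfrac12\log\mathbb E\,e^{-2Y}.
\end{equation}

Consider the random variable $W=U_S-\frac12\|Z_S\|_-^2$. Let $K\ge2$ and $c_K=\mathbb E\phi_K(x)^2\le C\log K$. Since $\wick{\phi_K^4}=(\wick{\phi_K^2})^2-4c_K\wick{\phi_K^2}-2c_K^2$, we have
$$U_{S,K}=\int\Big(Z_{S,K}^2-4c_K\chi\,(Z_{S,K}+n\rho)-2nc_K^2\chi^2\Big)dx .$$
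Using $\|Z_{S,K}\|_-\le\|Z_{S,K}\|_{L^2(\X)}$ and completing the square, we find
$$W_K\ge-Cn\log^2K .$$
The kernel estimates give $\|U_S-U_{S,K}\|_{L^2}\le Cn^2K^{-1/24}$. By (\ref{kernel}) and the equivalence of the $L^4$ and $L^2$ norms of quadratic polynomials,
$$\Big\|\,\|Z_S\|_-^2-\|Z_{S,K}\|_-^2\Big\|_{L^2}\le Cn^2K^{-1/24}\int\la k\ra^{-5/6}\big(\la k\ra^{-1/3}+|\widehat\rho(k)|\big)dk .$$
The last integral is bounded. Thus $Y=W/(\varepsilon n)$ satisfies
$$Y_K\ge-a\log^2K,\qquad\|Y-Y_K\|_{L^2}\le bK^{-1/24},\qquad a=C/\varepsilon,\quad b=Cn/\varepsilon .$$
Take $K=e^j$ with $j\in\mathbb N$. By (\ref{tail}), $\mathbb P(Y<-aj^2-1)\le C\exp(-cb^{-1/2}e^{j/48})$. There is an integer $j_0\le C\log(2n/\varepsilon)$ such that $cb^{-1/2}e^{j/48}\ge2a(j+1)^2+j$ for all $j\ge j_0$. Then
$$\mathbb E\,e^{-2Y}\le e^{2aj_0^2+2}+C\sum_{j\ge j_0}e^{-j}.$$
As $U_S\ge W$ and $\varepsilon$ is arbitrary, $e^{-sU_S}$ is integrable. Inserting the bound into (\ref{lsi}) and multiplying by $\varepsilon n$ gives (\ref{nel}).

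If $\rho=0$, the terms of $U_S-U_{S,K}$ belonging to different sets $\{i,j\}$ or $\{j\}$ are orthogonal. So $\|U_S-U_{S,K}\|_{L^2}\le CnK^{-1/8}$, and the same argument applies to $Y=U_S/(\varepsilon n)$ with $b=C/\varepsilon$.
\end{proof}

Up to a constant, the interaction in (\ref{HN}) equals $\frac\lambda{4N}U$ with $\rho=-\mu\chi/\lambda$. Segal's theorem \cite[Theorem X.58]{RS} states that the generator of a hypercontractive semigroup, plus a potential $V$ with $V$ and $e^{-V}$ in every $L^r$, $r<\infty$, is semibounded and essentially self-adjoint on the smooth vectors of the generator which lie in $D(V)$. By Lemma \ref{nelson} and (\ref{number}), $H_N$ is therefore essentially self-adjoint on
$$\cD=C^\infty\Big(\sum_jH_{0,j}\Big).$$
We denote its form domain by $\cQ$. Since $m\cN\le H_0$, inequality (\ref{nel}) shows that $\cQ$ does not depend on $\lambda$ and $\mu$, and that
\begin{equation}\label{formdom}
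\sum_j\la H_{0,j}\ra+\|\Xi\Psi\|_-^2\le C_N\la H_N+C_N\ra .
\end{equation}
Hence $\alpha_N$, $\|\Xi\Psi\|_-$ and, through (\ref{split}), $\beta_N$ are continuous on $\cQ$. The constant $C_N$ will be used only in density arguments.

Finally we solve (\ref{mf}). Let $\cR$ be the set of $\psi\in D(H_0)$ for which $\|\psi\|_{(r)}$ and $\|H_0\psi\|_{(r)}$ are finite for all $r$. Call a curve $a^t$ \emph{admissible} if $e^{itH_0}a^t$ is $C^1$ in each norm $\|\cdot\|_{(r)}$. For such curves we give $Da=\dot a+ih^ta$ the meaning
$$Da=e^{-itH_0}\partial_t\big(e^{itH_0}a\big)+\tfrac i2B(\mu\chi+\lambda\rho^t)a .$$

\begin{lemma}\label{exist}
For normalized $\psi^0\in\cR$, equation (\ref{mf}) has a unique global solution $\psi^t\in\cR$ which is $C^1$ in each norm $\|\cdot\|_{(r)}$. It conserves the norm and $\cE$, and $\rho\in C^1(\mathbb R,H^{1/4})$. The curves $\psi^t$ and $\zeta^t=h^t\psi^t$ are admissible, with
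\begin{equation}\label{zeta}
D\psi=0,\qquad D\zeta=\tfrac\lambda2B(\dot\rho)\psi .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi_n$ project onto $\cN\le n$. Replace $B$ by $\Pi_nB\Pi_n$ and $\psi^0$ by $\Pi_n\psi^0$. The nonlinearity becomes a smooth map of $\Pi_n\cH$. Standard semilinear theory \cite{Segal63} gives a local solution $\psi_n$, continuous in $D(H_0)$ and $C^1$ in $\cH$, such that $\zeta_n=i\dot\psi_n$ solves the truncated version of (\ref{zeta}). The norm and $\cE$ are conserved. So $\psi_n$ is global, and $\rho_n$ is bounded in $L^2$ uniformly in $n$ and $t$.

Fix a bounded time interval. As $B(f)$ changes $\cN$ by at most two, (\ref{number}) gives for real $f$
$$\big|\Im\la(\cN+1)^{2r}a,B(f)a\ra\big|\le C_r\|f\|_{L^2}\|a\|_{(r)}^2 .$$
By Gr\"onwall's lemma all $\|\psi_n\|_{(r)}$ are bounded uniformly in $n$. By (\ref{B2}), $\|\dot\rho_n\|_+\le C\|\psi_n\|_{(1)}\|\zeta_n\|$, so the same follows for $\|\zeta_n\|_{(r)}$.

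Consequently $\psi_n$ and $\zeta_n$ solve the untruncated equations up to sources of norm $O(1/n)$. Since $\|\rho_n-\rho_{n'}\|_+\le C\|\psi_n-\psi_{n'}\|$ and $B(f)$ is symmetric for real $f$, Gr\"onwall's lemma shows that $\psi_n$ is a Cauchy sequence in $\cH$, uniformly on the interval. By interpolation it converges in each norm $\|\cdot\|_{(r)}$. The same two steps then apply to $\zeta_n$. The limits satisfy (\ref{zeta}), and $H_0\psi=\zeta-\frac12B(\mu\chi+\lambda\rho)\psi$ shows that $\psi^t\in\cR$. The estimate for differences also gives uniqueness.
\end{proof}

\section{The large $N$ limit}

We abbreviate $\alpha(t)=\alpha_N(\Psi_N^t,\psi^t)$ and $\beta(t)=\beta_N(\Psi_N^t,\psi^t)$, and write $\Xi^t=\chi\,\wick{\Phi^2}/N-\rho^t$.

\begin{theorem}\label{main}
Let $m,\lambda>0$, $\mu\in\mathbb R$ and $T>0$. Let $\psi^t$ solve (\ref{mf}) with normalized $\psi^0\in\cR$. There is a constant $C$ such that for all $N\ge2$, all normalized symmetric $\Psi_N^0\in\cQ$ and all $|t|\le T$,
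$$\alpha(t)+|\beta(t)|+\|\Xi^t\Psi_N^t\|_-^2\le C\Big(\alpha(0)+\max\{\beta(0),0\}+\frac1N\Big).$$
In particular, if $\Psi_N^0=(\psi^0)^{\otimes N}$, then for $1\le n\le N$
\begin{equation}\label{rate}
\operatorname{tr}\Big|\gamma_n^{\Psi_N^t}-\big(|\psi^t\ra\la\psi^t|\big)^{\otimes n}\Big|\le C\sqrt{n/N}.
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Inequality (\ref{rate}) follows from (\ref{trace}), because a product state has $\alpha(0)=0$ and $\beta(0)=\frac\lambda{4N}\la\psi^0,R\psi^0\ra$.

\item Quenches from an interacting ground state are covered. Let $\mathcal K=\mathbb C$, and let $\Psi_N^0$ be a symmetric ground state of (\ref{HN}) with parameters $\lambda_0>0$ and $\mu_0=0$. Take $\psi^0=\Omega$, so that $\rho^0=0$. The energy of $\Psi_N^0$ is at most that of $\Omega^{\otimes N}$, which is zero. Hence $\la U\ra\le0$, and the last statement of Lemma \ref{nelson} gives $\sum_j\la H_{0,j}\ra\le C$. Thus $\beta(0)\le0$ and $\alpha(0)\le C/N$, and (\ref{rate}) holds for the evolution with any $\lambda$ and $\mu$.

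\item The mean value $\varphi$ of $\phi$ in the state $\psi^t$ need not vanish. After an $O(N)$ rotation it describes one component of size $\sqrt N\varphi$. This is the symmetry breaking situation of \cite{CHKM}.

\item The restriction to one space dimension enters through (\ref{kernel}) and Lemma \ref{nelson}. We do not treat higher dimensions, where further renormalization is needed.
\end{enumerate}
\end{remark}

Now let $\X=\mathbb R$. For a bounded open interval $I$, let $\mathfrak A_n(I)$ be the von Neumann algebra generated by the Weyl operators of the first $n$ components with test functions supported in $I$. Let $I_T$ be the open $(T+1)$-neighbourhood of $I$. If $A\in\mathfrak A_N(I)$ and $|t|\le T$, then
$$\tau_t^N(A)=e^{itH_N}Ae^{-itH_N}$$
lies in $\mathfrak A_N(I_T)$, and it does not depend on $\chi$ as long as $\chi=1$ on $I_T$ \cite{Segal67,GJ}. This consequence of the Trotter formula and of the finite propagation speed of the free field holds for any number of components. It defines the dynamics without cutoffs. We call a state $\varpi$ of one component \emph{locally regular} if on each $\mathfrak A_1(I)$ it is given by a unit vector $\psi_I\in\cR$.

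\begin{corollary}\label{cor}
For every locally regular $\varpi$ there are locally regular states $\varpi_t$ such that, for $A\in\mathfrak A_n(I)$, $n\le N$ and $|t|\le T$,
$$\big|\varpi^{\otimes N}\big(\tau_t^N(A)\big)-\varpi_t^{\otimes n}(A)\big|\le C_{I,T}\sqrt{n/N}\,\|A\| .$$
On $\mathfrak A_1(I)$ the state $\varpi_t$ is given by the solution of (\ref{mf}) with $\psi^0=\psi_{I_T}$ and any $\chi$ equal to one on $I_T$.
\end{corollary}

\begin{proof}
The first term is the expectation of $A$ in $e^{-itH_N}\psi_{I_T}^{\otimes N}$, so (\ref{rate}) applies. That term does not depend on the choice of $\chi$ and $\psi_{I_T}$. Hence neither does its limit, and $\varpi_t$ is well defined.
\end{proof}

The vacuum, shifted by a constant field $\varphi(0)$ and a constant momentum $\dot\varphi(0)$, is locally regular. In this case $\varpi_t$ is translation invariant, being a limit of such states, and Gaussian, since $h^t$ is quadratic. Equation (\ref{mf}) then takes the form used in the physics literature:
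$$\ddot\varphi+M^2\varphi=0,\qquad\ddot f_k+(k^2+M^2)f_k=0,$$
$$M^2=m^2+\mu+\lambda\varphi^2+\lambda\int\frac{dk}{2\pi}\Big(|f_k|^2-\frac1{2\omega(k)}\Big),$$
with mode functions starting from $f_k(0)=(2\omega(k))^{-1/2}$ and $\dot f_k(0)=-i\omega(k)f_k(0)$.

\medskip
The theorem rests on two estimates which, as in \cite{P1}, hold for all $\Psi$ and make no reference to the dynamics. In both, $N\ge2$, $\Psi\in\cQ$ is normalized and symmetric, $\psi\in\cR$ is normalized with $\|\psi\|_{(2)}\le M$, and $\rho=\la\psi,B(\cdot)\psi\ra$. The constants depend on $M$ but not on $N$ or $\Psi$.

\begin{lemma}\label{lower}
There is a constant $C_0$ such that
$$\beta_N(\Psi,\psi)\ge\frac\lambda{32}\|\Xi\Psi\|_-^2-\frac14\alpha_N(\Psi,\psi)-C_0\Big(\|q_1\Psi\|^2+\frac1N\Big).$$
\end{lemma}

The part of $\frac\lambda{4N}U$ which involves the first component is
$$V_1=\frac\lambda2\int F_1\Xi'\,dx+\frac\lambda{4N}R_1,\qquad\Xi'=\frac1N\sum_{j\ge2}F_j .$$
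For $O=|a\ra\la b|$ we define
\begin{equation}\label{J}
J_N(\Psi,O)=\frac\lambda2\int\big\la\,\la F(x)a|_1\Psi,\;\Xi'(x)\la b|_1\Psi\big\ra dx+\frac\lambda{4N}\big\la\,\la Ra|_1\Psi,\;\la b|_1\Psi\big\ra ,
\end{equation}
and we extend $J_N$ linearly in $O$. By (\ref{pair}), $J_N(\Psi,O)=\la\Psi,V_1O_1\Psi\ra$ for $\Psi\in\cD$.

\begin{lemma}\label{comm}
The functional $J_N$ is continuous in $\Psi\in\cQ$, and in $a$ and $b$ for the norm $\|\cdot\|_{(2)}$. If $\|a\|_{(2)},\|b\|_{(2)}\le M$, then
$$\Big|J_N(\Psi,O)-\frac\lambda2\int\la F(x)\psi,O\psi\ra\,\la\Xi(x)\ra\,dx\Big|\le C\Big(\|q_1\Psi\|\,\|\Xi\Psi\|_-+\frac1N\Big).$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $|t|\le T$. We drop the index $t$ and write $\Psi=\Psi_N^t$ and $\sigma=\mu\chi+\lambda\rho$. By Lemma \ref{exist}, the quantities $\|\psi\|_{(r)}$, $\|h\psi\|_{(r)}$, $\|\sigma\|_{L^2}$ and $\|\dot\rho\|_+$ are bounded.

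\emph{The weight.} Let $(v_\ell)$ be an orthonormal basis of $L^2(\X)$ consisting of real Schwartz functions (smooth functions on the circle). Put $u_\ell=\omega^{1/2}v_\ell$ and $Q_\ell=\phi(u_\ell)$. Then
$$B(\sigma)=\sum_{\ell,\ell'}\la v_\ell,\kappa v_{\ell'}\ra\,\wick{Q_\ell Q_{\ell'}},\qquad\kappa=\omega^{-1/2}\chi\sigma\,\omega^{-1/2}.$$
By (\ref{kernel}) and Rellich's theorem, $\kappa$ stays in a compact set of Hilbert--Schmidt operators. By (\ref{number}) we can thus choose $d$, independent of $t$, so that the terms with $\max(\ell,\ell')>d$ sum to a form bounded by $\frac12(1+H_0)$. The other terms are bounded by $C(1+w)$, where
$$w=\sum_{\ell\le d}Q_\ell^2\le C(1+H_0).$$
For a sufficiently large constant $L$, the operator $A=h-e+L(1+w)$ therefore satisfies
$$\tfrac34(1+H_0)+C_0\le A\le C(1+H_0).$$
Define $\Gamma=\la q_1A_1q_1\ra+\beta$. Lemma \ref{lower} gives
\begin{equation}\label{coer}
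\frac12\alpha+\frac\lambda{32}\|\Xi\Psi\|_-^2-\frac{C_0}N\le\Gamma\le C\alpha+\beta .
\end{equation}
The operator $O=A-qAq=|A\psi\ra\la\psi|+|\psi\ra\la A\psi|-\la\psi,A\psi\ra p$ has finite rank, and $O\psi=A\psi$. By (\ref{split}),
\begin{equation}\label{Gamma}
\Gamma=\frac{\la H_N\ra}N-\cE(\psi)+L\big(1+\la w_1\ra\big)-\la O_1\ra .
\end{equation}
The first two terms are constant in time. We differentiate the other two.

\emph{The derivative of $\la w_1\ra$.} Let $G=w/(1+\epsilon w)$, regarded as a function of $Q_1,\dots,Q_d$. It commutes with the interaction. For $\Psi\in\cD$ the canonical commutation relations give
$$-2\Im\la H_N\Psi,G_1\Psi\ra=\Re\sum_{\ell\le d}\la\pi_1(u_\ell)\Psi,(\partial_\ell G)_1\Psi\ra .$$
The right side is continuous on $\cQ$ by (\ref{formdom}), so the identity extends to $D(H_N)$. Integrated in time along the solution, it extends to initial data in $\cQ$. Letting $\epsilon\to0$ by dominated convergence, we obtain
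\begin{equation}\label{dw}
\frac d{dt}\la w_1\ra=\la w_1'\ra,\qquad w'=i[H_0,w]=\sum_{\ell\le d}\big(\pi(u_\ell)Q_\ell+Q_\ell\pi(u_\ell)\big).
\end{equation}

\emph{The derivative of $\la O_1\ra$.} Put $A'=\frac\lambda2F(\dot\rho)+Lw'$. By (\ref{number}), $\pm A'\le C(1+H_0)$. We have $\dot e=\frac\lambda2\int\dot\rho\,\rho$, and $w$ commutes with $B(\sigma)$. Lemma \ref{exist} therefore shows that $A\psi$ is admissible and that $D(A\psi)=A'\psi$. Extending $D$ to finite rank operators by the Leibniz rule, we get $DO=A'-qA'q$. We claim that
\begin{equation}\label{dO}
\frac d{dt}\la O_1\ra=\la(DO)_1\ra-2\Im J_N(\Psi,O).
\end{equation}
To see this, first apply $e^{-\epsilon H_0}$ to the vectors from which $O$ is built, and call the result $O^\epsilon$. The terms of (\ref{split}) which do not involve the first component commute with $O_1^\epsilon$. Thus for $\Psi\in\cD$
$$-2\Im\la H_N\Psi,O_1^\epsilon\Psi\ra=\la i[h,O^\epsilon]_1\ra-2\Im J_N(\Psi,O^\epsilon).$$
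By Lemma \ref{comm} this extends to $D(H_N)$. It gives (\ref{dO}) for $O^\epsilon$, and the time integrated version extends to initial data in $\cQ$. For an admissible curve $a$, we have $e^{-\epsilon H_0}a\to a$ and $D(e^{-\epsilon H_0}a)\to Da$ in every norm $\|\cdot\|_{(r)}$, locally uniformly in time. Letting $\epsilon\to0$ proves (\ref{dO}).

\emph{The cancellation.} The expressions $\la F(x)\psi,w\psi\ra$ and $\la F(x)\psi,\psi\ra$ are real. Hence
$$2\Im\la F(x)\psi,O\psi\ra=2\Im\la B(x)\psi,h\psi\ra=\dot\rho(x).$$
Lemma \ref{comm} now gives
$$2\Im J_N(\Psi,O)=\frac\lambda2\int\dot\rho\,\la\Xi\ra\,dx+r,\qquad|r|\le C\Big(\|q_1\Psi\|\,\|\Xi\Psi\|_-+\frac1N\Big).$$
On the other hand, by symmetry, $\la A_1'\ra=\frac\lambda2\int\dot\rho\,\la\Xi\ra dx+L\la w_1'\ra$. Inserting (\ref{dw}) and (\ref{dO}) into (\ref{Gamma}), we are left with
$$\dot\Gamma=\la q_1A_1'q_1\ra+r .$$
By (\ref{coer}) it follows that
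$$|\dot\Gamma|\le C\Big(\alpha+\|\Xi\Psi\|_-^2+\frac1N\Big)\le C\Big(\Gamma+\frac{C_0+1}N\Big).$$
Gr\"onwall's lemma and (\ref{coer}) give the asserted bound for $\Gamma$, $\alpha$ and $\|\Xi\Psi\|_-^2$. The bound for $|\beta|$ follows from $\beta\le\Gamma$ and Lemma \ref{lower}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
By continuity we may assume $\Psi\in\cD$. Put $\eta^2=\|q_1\Psi\|^2+N^{-1}$. The choice of $\rho$ means that $pF(x)p=0$. Therefore
$$F=z+y+y^*,\qquad z=qFq,\qquad y=pF=pFq,\qquad y^*=Fp .$$
By (\ref{B1}) and (\ref{B2}),
\begin{equation}\label{y}
\|y_1^*\Psi\|_-\le C,\qquad\|y_1\Psi\|_+\le C\|q_1\Psi\| .
\end{equation}
Although $y_j^*\Psi$ is not small, its average over $j$ is. This is the symmetrization argument of \cite{P1}. For $i\ne j$ the operators $y_i$ and $y_j^*$ commute. In the scalar product of $\|\cdot\|_-$ we thus have
$$|\la y_i^*\Psi,y_j^*\Psi\ra_-|=|\la y_j\Psi,y_i\Psi\ra_-|\le C\|q_1\Psi\|^2 .$$
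There are at most $N$ diagonal terms. So for every set $S$ of components
\begin{equation}\label{ysum}
\Big\|\frac1N\sum_{j\in S}(y_j+y_j^*)\Psi\Big\|_-\le C\eta .
\end{equation}
With $X=\|N^{-1}\sum_{j=1}^Nz_j\Psi\|_-$ this yields
\begin{equation}\label{XiX}
\|\Xi\Psi\|_-\le X+C\eta .
\end{equation}

Split $U=U^{\rm bad}+U'$, where
$$U^{\rm bad}=\sum_{i\ne j}q_iq_j\Big(\int F_iF_j\,dx\Big)q_iq_j+\sum_jq_jR_jq_j=\sum_SP_SU_SP_S .$$
Every pair term of $U'$ contains a projector $p$, so (\ref{pair}) applies to it. Using the symmetry of $\Psi$,
$$\frac{\la U'\ra}{N^2}=2\Re\int\Big\la\frac1N\sum_{j\ge2}(2z_j+y_j+y_j^*)\Psi,\;y_1\Psi\Big\ra dx+\frac1N\la R_1-q_1R_1q_1\ra .$$
Since $y_1=p_1y_1$ and $p_1z_1=0$, we may add $2z_1$ to the sum. The last term is at most $3\|R\psi\|/N\le C/N$ in absolute value. Hence (\ref{y}) and (\ref{ysum}) give
\begin{equation}\label{Uprime}
N^{-2}|\la U'\ra|\le C(X+\eta)\eta\le\tfrac14X^2+C\eta^2 .
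\end{equation}

For $U^{\rm bad}$ we apply Lemma \ref{nelson} to each vector $P_S\Psi$ with $S\ne\emptyset$, taking $\varepsilon=\min(1,m/\lambda)$. Since $|S|\le N$ and $\log^2(2|S|/\varepsilon)\le C|S|$,
$$\la U^{\rm bad}\ra\ge\sum_S\Big(\tfrac12\|Z_SP_S\Psi\|_-^2-\varepsilon N\la P_S\Psi,\cN_SP_S\Psi\ra-CN|S|\,\|P_S\Psi\|^2\Big).$$
We have $\sum_jz_j=\sum_SP_SZ_SP_S$. By orthogonality, $N^2X^2\le\sum_S\|Z_SP_S\Psi\|_-^2$. The other two sums are evaluated by (\ref{count}), and we arrive at
\begin{equation}\label{Ubad}
N^{-2}\la U^{\rm bad}\ra\ge\tfrac12X^2-\varepsilon\la q_1\cN_1q_1\ra-C\|q_1\Psi\|^2 .
\end{equation}
Add (\ref{Uprime}) and (\ref{Ubad}), and use $X^2\ge\frac12\|\Xi\Psi\|_-^2-C\eta^2$ from (\ref{XiX}). After multiplication by $\lambda/4$ the lemma follows, because $\lambda\varepsilon\cN\le H_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{comm}]
For $\|c\|_{(1)}\le M$ we have
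\begin{equation}\label{Xiprime}
\Xi'(x)\la c|_1\Psi=\la c|_1\Xi(x)\Psi-\frac1N\la F(x)c|_1\Psi .
\end{equation}
By (\ref{B2}), its norm $\|\cdot\|_-$ is at most $C(\|\Xi\Psi\|_-+N^{-1})$. Together with (\ref{B2}), (\ref{formdom}) and $\|Ra\|\le C\|a\|_{(2)}$, this shows that $J_N$ is well defined and continuous. The second term of (\ref{J}) is bounded by $C/N$.

Let $\delta=\|q_1\Psi\|\,\|\Xi\Psi\|_-+N^{-1}$, $\Theta=\la\psi|_1\Psi$ and $g(x)=\la\psi,F(x)a\ra$. Then $\|g\|_+\le C$. Inserting $1=p_1+q_1$ gives
$$\la F(x)a|_1\Psi=\overline{g(x)}\,\Theta+\la F(x)a|_1q_1\Psi,\qquad\la b|_1\Psi=\la b,\psi\ra\Theta+\la b|_1q_1\Psi .$$
In the first identity the last term has norm $\|\cdot\|_+$ at most $C\|q_1\Psi\|$, by (\ref{B2}). Using (\ref{Xiprime}) with $c=b$, the integral in (\ref{J}) therefore equals
$$\int g(x)\,\big\la\Xi'(x)\Theta,\la b|_1\Psi\big\ra\,dx+O(\delta).$$
The second identity and (\ref{Xiprime}) with $c=\psi$ turn this into
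$$\la b,\psi\ra\int g(x)\,\la\Xi'(x)\Theta,\Theta\ra\,dx+O(\delta).$$
By (\ref{Xiprime}) once more, $\la\Xi'\Theta,\Theta\ra$ differs from $\la\Xi\Psi,p_1\Psi\ra=\la\Xi\ra-\la\Xi\Psi,q_1\Psi\ra$ by $O(1/N)$ in the norm $\|\cdot\|_-$. Hence it differs from $\la\Xi\ra$ by $O(\delta)$. Since $\la b,\psi\ra g(x)=\la F(x)\psi,O\psi\ra$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BVHS} D. Boyanovsky, H. J. de Vega, R. Holman and J. F. J. Salgado, Analytic and numerical study of preheating dynamics, Phys. Rev. D 54 (1996), 7570.

\bibitem{BK} C. Brennecke and W. Kroschinsky, preprint on the derivation of the time dependent Gross--Pitaevskii equation (2024).

\bibitem{BS} C. Brennecke and B. Schlein, Gross--Pitaevskii dynamics for Bose--Einstein condensates, Anal. PDE 12 (2019), 1513.

\bibitem{CJP} S. Coleman, R. Jackiw and H. D. Politzer, Spontaneous symmetry breaking in the $O(N)$ model for large $N$, Phys. Rev. D 10 (1974), 2491.

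\bibitem{CHKM} F. Cooper, S. Habib, Y. Kluger and E. Mottola, Nonequilibrium dynamics of symmetry breaking in $\lambda\Phi^4$ theory, Phys. Rev. D 55 (1997), 6471.

\bibitem{CM} F. Cooper and E. Mottola, Initial-value problems in quantum field theory in the large-$N$ approximation, Phys. Rev. D 36 (1987), 3114.

\bibitem{PMFC} F. del Pozo, T. Morvan, I. Fr\'erot and N. Cherroret, Entanglement entropy across the dynamical phase transition in the quantum $O(N)$ model, arXiv:2605.23600.

\bibitem{Donald} M. Donald, The classical field limit of $P(\varphi)_2$ quantum field theory, Commun. Math. Phys. 79 (1981), 153.

\bibitem{GJ} J. Glimm and A. Jaffe, A $\lambda\phi^4$ quantum field theory without cutoffs. I, Phys. Rev. 176 (1968), 1945.

\bibitem{Gross} L. Gross, Logarithmic Sobolev inequalities, Amer. J. Math. 97 (1975), 1061.

\bibitem{Hepp} K. Hepp, The classical limit for quantum mechanical correlation functions, Commun. Math. Phys. 35 (1974), 265.

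\bibitem{KP} A. Knowles and P. Pickl, Mean-field dynamics: singular potentials and rate of convergence, Commun. Math. Phys. 298 (2010), 101.

\bibitem{K1} A. Kupiainen, On the $1/n$ expansion, Commun. Math. Phys. 73 (1980), 273.

\bibitem{K2} A. Kupiainen, $1/n$ expansion for a quantum field model, Commun. Math. Phys. 74 (1980), 199.

\bibitem{LLO} R. Liu, S. Liu and T. Oh, Hyperbolic $O(N)$ linear sigma model and its mean-field limit, preprint (2025).

\bibitem{N1} E. Nelson, A quartic interaction in two dimensions, in: Mathematical Theory of Elementary Particles, MIT Press (1966), 69.

\bibitem{N2} E. Nelson, The free Markoff field, J. Funct. Anal. 12 (1973), 211.

\bibitem{P1} P. Pickl, A simple derivation of mean field limits for quantum systems, Lett. Math. Phys. 97 (2011), 151.

\bibitem{P2} P. Pickl, Derivation of the time dependent Gross--Pitaevskii equation with external fields, Rev. Math. Phys. 27 (2015), 1550003.

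\bibitem{RS} M. Reed and B. Simon, Methods of Modern Mathematical Physics II, Academic Press (1975).

\bibitem{SB} B. Sciolla and G. Biroli, Quantum quenches, dynamical transitions, and off-equilibrium quantum criticality, Phys. Rev. B 88 (2013), 201110.

\bibitem{Segal63} I. Segal, Non-linear semi-groups, Ann. of Math. 78 (1963), 339.

\bibitem{Segal67} I. Segal, Notes toward the construction of nonlinear relativistic quantum fields. I, Proc. Natl. Acad. Sci. USA 57 (1967), 1178.

\bibitem{SSZZ} H. Shen, S. Smith, R. Zhu and X. Zhu, Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization, Ann. Probab. 50 (2022), 131.

\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu, Large $N$ limit of the $O(N)$ linear sigma model in 3D, Commun. Math. Phys. 394 (2022), 953.

\bibitem{SC} S. Sotiriadis and J. Cardy, Quantum quench in interacting field theory: a self-consistent approximation, Phys. Rev. B 81 (2010), 134305.

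\end{thebibliography}

\end{document}
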